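# Sharp asymptotics of the finite cluster size distribution in supercritical planar percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** For bond percolation on the square lattice with any $p\in(1/2,1)$, we prove that the cluster of the origin has exactly $n$ sites with probability $(\Lambda_p+o(1))\,n^{-1/4}e^{-\omega\sqrt n}$. The rate $\omega$ was found by Alexander, Chayes and Chayes in 1990. The power of $n$ confirms the two-dimensional prediction made by Lubensky and McKane in 1981.

## 1. Introduction

Fix $p\in(1/2,1)$. Let $\mathcal C$ be the open cluster of the origin and $\theta=P(|\mathcal C|=\infty)$. Let $\tau$ be the inverse correlation length of the dual, subcritical, percolation. Put
$$K=\{t\in\mathbb R^2: t\cdot x\le\tau(x)\ \text{for all }x\},\qquad \omega=2\sqrt{|K|/\theta},$$
where $|K|$ is the area of the Wulff shape $K$.

**Previous results.** Aizenman, Delyon and Souillard [1] proved a lower bound of the form $e^{-C\sqrt n}$. Alexander, Chayes and Chayes [4] proved
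$$\log P(|\mathcal C|=n)=-(\omega+o(1))\sqrt n .$$
The droplet was studied further by Alexander [2, 3], Cerf [8] and Hammond [13]. To my knowledge, the available estimates all leave an error in the exponent that is a positive power of $n$. For example, for a dual circuit enclosing area $l^2$, the lower bound in [3] has error $O(l^{1/3}(\log l)^{2/3})$.

Asymptotics up to a factor $1+o(1)$ under an area constraint are known for simpler objects: random walks [10], a self-avoiding arc joining the two sides of a quadrant (Hryniv and Ioffe [14]), and the collapsed partially directed polymer (Legrand and Pétrélis [15]). For percolation, Lubensky and McKane [16] predicted from field theory that the number $P(|\mathcal C|=n)/n$ of $n$-clusters per site behaves like $n^{-5/4}e^{-\mathrm{const}\sqrt n}$. We prove this throughout the supercritical phase.

**Theorem 1.** For every $p\in(1/2,1)$ there is $\Lambda_p\in(0,\infty)$ such that
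$$P(|\mathcal C|=n)\sim\Lambda_p\,n^{-1/4}e^{-\omega\sqrt n}\qquad(n\to\infty).$$

Summing gives $P(n\le|\mathcal C|<\infty)\sim(2\Lambda_p/\omega)\,n^{1/4}e^{-\omega\sqrt n}$. The constant is given by (16), though not in closed form.

**Theorem 2.** The mean number per site of finite clusters that have exactly $a$ sites once their holes are filled is asymptotic to $\Lambda'_p\,a^{-5/4}e^{-2\sqrt{|K|a}}$, with $\Lambda_p'\in(0,\infty)$.

**Method.** The central idea comes from [15]. A linearly varying tilt, which goes back to [10], makes a large area typical for a walk. A hard geometric constraint is then felt only near the two ends, where it contributes two escape probabilities to a local limit theorem. A Laplace sum finishes the computation.

We cut the dual cluster around $\mathcal C$ into four directed arcs whose mutual avoidance is a constraint of this kind. Three further points need work: the existence of the cuts, the degeneracy of the Laplace sum for a closed curve, and the random interior of the cluster. We also use skeletons as in [4, 11], renewal decompositions in the spirit of [5, 6, 7], and the extraction of a Bernoulli part as in [9].

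## 2. Preliminaries

Identify the sites with the unit squares, or *cells*, of $\mathbb Z^2$. An edge of $\mathbb Z^2$ is *black* if the bond crossing it is closed. Black edges form a percolation with parameter $q=1-p<1/2$. We write $\leftrightarrow$ for black connection, so that $\tau(x)=-\lim n^{-1}\log P(0\leftrightarrow\lfloor nx\rfloor)$. Paths and circuits are self-avoiding. The anticlockwise quarter turn is $J$. Constants $c,C>0$ may depend on $p$ and on parameters already fixed.

Besides classical limit theorems and planar duality, we use three known facts.

* **(F1)** [12] The Harris and BK inequalities hold. The function $\tau$ is a norm with the lattice symmetries, and $P(0\leftrightarrow x)\le e^{-\tau(x)}$. The number of vertices in the black cluster of $0$ has an exponential tail.
* **(F2)** ([6]; [7, Theorem B]) The curve $\partial K$ is analytic and has strictly positive curvature.
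* **(F3)** ([2]; see also [11, Chapter 2]) A rectifiable Jordan curve enclosing area $|K|$ has $\tau$-length $2|K|+\delta$ with $\delta\ge0$, and $\delta=0$ for $\partial K$. If $\delta$ is small, the curve is within Hausdorff distance $C\sqrt\delta$ of a translate of $\partial K$.

By (F2), a disc of fixed radius rolls freely inside $K$. So if $t\in\partial K$ has outer unit normal $\mu$, then
$$\tau(z)-t\cdot z\ge c\,(|z|-\mu\cdot z)\qquad(z\in\mathbb R^2).\tag{1}$$

Parametrize the right half of $\partial K$ as $t(h)=(\varphi(h),h)$, for $|h|<\tau(e_2)$. The function $\varphi$ is even and $\varphi''<0$. The normal at $t(h)$ is proportional to $(1,-\varphi'(h))$. The lower half of $\partial K$ is the graph of $-\varphi$.

Define $\kappa$ by $\varphi(\kappa)=\kappa$, so that $\varphi'(\kappa)=-1$. Fix $h_*>\kappa$ with $|\varphi'(h_*)|\le3/2$. The points $\zeta_j^*=J^j(-\kappa,-\kappa)$, $j\in\mathbb Z/4$, divide $\partial K$ into quarters.

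### Rings

For a finite connected subgraph $D$ of $\mathbb Z^2$, let $|D|$ be its number of vertices and $w(D)$ the probability that it is a black cluster. A *ring* is such a graph together with one of its bounded faces $F$. We write $\gamma$ for the outer circuit of $F$, $a(D)$ for the area enclosed by $\gamma$, and $|F|$ for the number of cells in $F$. Areas are always parametrized as
$$a=|K|R^2 .$$

Let $P_D$ be the law conditioned on $D$ being a black cluster. The edges not touching $D$ remain independent. The cells of $F$ that are not surrounded by a black circuit lying in $F$ form one open cluster, whose size we call $S$. Every finite open cluster arises from exactly one ring, and $\gamma$ is its outer boundary. Hence
$$P(|\mathcal C|=n)=n\sum_D w(D)\,P_D(S=n).\tag{2}$$

Sums over rings are taken modulo translation. We may root a ring so that the lexicographically least vertex of $\gamma$ is $0$. The total weight of a set of rings is then the probability that one of them occurs with this root.

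Put $b(D)=E_DS-\theta a(D)$. Then
$$b(D)=-\theta\,(a(D)-|F|)+\sum_{x\in F}\beta_x.\tag{3}$$
Here $\beta_x$ is the probability, in an unconditioned percolation, that the cell $x$ is surrounded by a black circuit but by none lying in $F$. By (F1), $0\le\beta_x\le Ce^{-c\,d(x,D)}$. Therefore
$$b(D)+\theta\,(a(D)-|F|)\le C|D|.\tag{4}$$

Most of the paper proves the following statement. Its case $f=1$ is Theorem 2.

**Theorem 3.** There is a finite nonzero measure $\mathfrak m$ on $\mathbb R$ such that, for every bounded continuous $f$, as $a\to\infty$,
$$\sum_{a(D)=a}w(D)\,f(b(D)/R)=\Big(\int f\,d\mathfrak m+o(1)\Big)R^{-5/2}e^{-2|K|R}.$$

## 3. Three geometric lemmas

A polygon is *inscribed* in a path or circuit if its vertices are visited in order.

**Lemma 4.** Given $M,\delta>0$, there is $\rho>0$ such that the following holds for large $n$ and all $\mathcal L$. The probability that some black path or circuit through $0$, with at most $Mn$ edges, has an inscribed polygon with at most $\rho n$ vertices and $\tau$-length at least $\mathcal L$ is at most $e^{-\mathcal L+\delta n}$.

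*Proof.* By BK, each polygon has probability at most $e^{-\mathcal L}$. There are at most $\sum_{k\le\rho n+1}4^k\binom{\lceil2Mn\rceil+2k}{2k}$ polygons. This is at most $e^{\delta n}$ for small $\rho$. ∎

Define
$$\mathcal Y_0=\{0\}\cup\{x_1\ne0\},\qquad \mathcal Y_1=\{0\}\cup\{x_1<0,\ x_1+x_2<0\}\cup\{x_2>0,\ x_1+x_2>0\}.$$
The *$L$-skeleton* of a path from $x$ to $x'$ is the polygon $u^0=x,u^1,\dots,u^k,x'$. Here $u^{i+1}$ is the first vertex after $u^i$ at distance at least $L$ from $u^i$, as long as such a vertex exists.

**Lemma 5 (detours).** There are $\delta_0,L_0>0$ with the following property. Let $t\in\partial K$ have normal $\mu$. Take either $\mathcal Y=\mathcal Y_0$ and $\mu_1\ge1/2$, or $\mathcal Y=\mathcal Y_1$ and $\mu=(1,1)/\sqrt2$. Let $L\ge L_0$ be an integer. Let $\pi$ be a path from $x$ to $x'$, with $n=|x'-x|$ large in terms of $L$. Suppose its $L$-skeleton has $\tau$-length at most $t\cdot(x'-x)+\delta_0n$.

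Then there are at least $n/(2000L)$ disjoint paths, called detours, each with a distinguished vertex $v$, such that:

1. Each has at most $150L$ edges and meets $\pi$ exactly at its two endpoints.
2. The downward ray from $v$ misses $\pi$, and $x_1+n/10\le v_1\le x_1'-n/10$.
3. The detours bypass disjoint parts of $\pi$. If any set of them is substituted into $\pi$, the vertices of the new path lie in $v+\mathcal Y$ for each of their distinguished vertices $v$.

*Proof.* By (1) and Cauchy–Schwarz, the average of $|(u^{i+1}-u^i)/L-\mu|$ over $i<k$ is at most $C\sqrt{\delta_0}+1/L$. Take $\delta_0$ and $1/L_0$ small. The discrete Hardy–Littlewood maximal inequality gives at least $k/4$ indices $i\in[k/3,2k/3]$ such that
$$|u^{i+r}-u^i-rL\mu|\le|r|L/100\quad\text{whenever }0\le i+r\le k .$$
Select $k/800$ of them, mutually at least $200$ apart.

Let $u=u^i$ be selected. The portion $\pi_r$ of $\pi$ from $u^{i+r}$ to the next skeleton point lies within $(2+|r|/100)L$ of $u+rL\mu$. This has three consequences.

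* Portions meeting the columns from $u_1-10L$ to $u_1+10L$ have $|r|\le24$ and lie within $27L$ of $u$.
* Portions meeting the column $u_1\pm10L$ have $\pm r\ge8$.
* Portions with $r\ge8$ lie strictly to the right of $u$, and those with $r\le-8$ lie strictly to the left.

When $\mu=(1,1)/\sqrt2$, the same statements hold for rows.

For $\mathcal Y_0$, start at the lowest vertex of $\pi$ in column $u_1-10L$. Go down to row $u_2-30L$, right to column $u_1+10L$, and up until $\pi$ is met. Put $v=u-(0,30L)$.

For $\mathcal Y_1$, put $v=u+(10L,-10L)$. Start at the rightmost vertex of $\pi$ in the row of $v$. Go right to $v$, and then up until $\pi$ is met. What remains of $\pi$ lies in the open south-west and north-east quadrants of $u$, which are contained in $v+\mathcal Y_1$.

Each detour lies within $40L$ of its point $u$. Different selected points differ by at least $98L$ in the first coordinate, and also in the second for $\mathcal Y_1$. Properties 1–3 follow. ∎

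Let $\mathsf L(v)$ be the column of $v$ in the case $\mathcal Y_0$. In the case $\mathcal Y_1$, let it be the union of the column, the row and the line of slope $-1$ through $v$. Different detours have different lines. A connected subgraph that has a vertex in $v+\mathcal Y$ and avoids $\mathsf L(v)$ lies in $v+\mathcal Y$.

**Lemma 6 (decorations).** Fix $M,\delta,\varepsilon'>0$. Let $\mathcal P$ be an ordered family of paths or circuits through $0$ with at most $Mn$ vertices. Suppose each member has at least $\delta n$ distinguished vertices, no two of whose sets $\mathsf L(v)$ share a line. Let $\Gamma$ be the first black member of $\mathcal P$. Delete its edges, and call the remaining black components that meet $\Gamma$ and contain an edge *decorations*.

For large $n$, conditionally on $\Gamma=\pi$, the following has probability at least $1-e^{-cn}$: every decoration has at most $\varepsilon'n$ vertices, and at least $cn$ of the sets $\mathsf L(v)$ meet no decoration.

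*Proof.* Given $\Gamma=\pi$, the other edges are conditioned on a decreasing event. Failure is increasing, so by Harris we may take these edges independent. The size bound follows from (F1).

Explore the decorations one at a time. The total size of those with more than $r$ vertices is dominated by a sum of $Mn$ independent copies of $Z1_{Z>r}$, where $Z$ is the size of a black cluster. A disc of radius $s\ge1$ meets at most $10s$ of the sets $\mathsf L(v)$. So, for a large fixed $r$, these large decorations meet at most $\delta n/2$ of the sets, except with probability $e^{-cn}$.

Condition on the large decorations. The edges not touching them are again conditioned on a decreasing event, so we may again take them independent. For each set $\mathsf L(v)$ not yet met, let $S_v$ consist of the vertices of $\pi$ within distance $r$ of it and outside the large decorations. If no vertex of $S_v$ has a black edge off $\pi$, then no decoration meets $\mathsf L(v)$.

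Each vertex lies in at most $10r$ sets $S_v$. We can therefore choose $cn$ of these sets that have bounded size and are pairwise disjoint and non-adjacent. The corresponding events are independent, with probabilities bounded below. A binomial estimate finishes the proof. ∎

## 4. Bridges

A *bridge* $\xi$ is a finite connected subgraph containing $0$ and a point $X(\xi)=(\ell,y)$ with $\ell\ge1$, all of whose other vertices satisfy $0<x_1<\ell$. We call $\ell$ its width. Let $A(\xi)=\int x_1\,dx_2\in\mathbb Z$, taken along the highest path in $\xi$ from $0$ to $X(\xi)$.

A *piece* is a bridge that meets no inner column in a single vertex. Every bridge is uniquely a concatenation of pieces. When two bridges are concatenated, the only edges touching both are the four at the common vertex, and each carries one surplus factor $p$. Thus $\bar w=w/p^4$ is multiplicative.

**Proposition 7.** For $|h|\le h_*$, the formula $\nu_h(\xi)=\bar w(\xi)e^{t(h)\cdot X(\xi)}$ defines a probability law on pieces. Moreover $\sum_\xi\nu_h(\xi)e^{c_0|\xi|}\le C$ for some $c_0>0$, uniformly in $h$.

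*Proof.* Write $t=t(h)$. The pieces with given $X=(\ell,y)$ and $|\xi|=s$ have total weight at most
$$\min(e^{-\tau(X)},Ce^{-cs})\le Ce^{-h_*|y|-c's},$$
because $\tau(X)\ge\tau(e_2)|y|$ and $h_*<\tau(e_2)$. For large $M$, this gives the exponential bound for the pieces with $|\xi|>M\ell$.

For the others, it suffices to show that the cluster of $0$ is such a piece, ending at a given $X$, with probability at most $Ce^{-t\cdot X-c\ell}$. Let $\pi$ be the highest black path from $0$ to $X$ through the open strip. Take $L$ large. By Lemma 4, we may assume that $\pi$ satisfies the hypothesis of Lemma 5, at a cost $e^{-t\cdot X-\delta_0\ell/2}$.

Given $\pi$, the edges below it are unconditioned. So at least $c\ell$ of its $\mathcal Y_0$-detours are black, except with conditional probability $e^{-c\ell}$. Apply Lemma 6 to the family of all paths obtainable by such substitutions. Except with conditional probability $e^{-c\ell}$, the cluster meets an inner column in a single vertex, and so is not a piece. Both exceptional events have probability at most $e^{-c\ell}P(0\leftrightarrow X)\le e^{-c\ell-t\cdot X}$, as required.

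It follows that $G(s)=\sum_{\text{pieces}}\bar w\,e^{st\cdot X}$ is continuous near $s=1$. The same sum over bridges equals $\sum_{k\ge1}G(s)^k$. It is finite for $0<s<1$ by (F1), so $G(1)\le1$.

For $s>1$, the definition of $\tau$ gives $x\in\mathbb Z^2$ with $x_1>0$, and an integer $r$, such that
$$\varrho:=P(0\leftrightarrow x\text{ in }B(0,r))>e^{-st\cdot x}.$$
By Harris, with probability at least $c\varrho^k$, a black path joins $0$ to $X=kx+2(r+1)e_1$ through the open strip and within bounded distance of the segment $[0,X]$. Condition on the first such path. By Harris and (F1), its decorations avoid the two end columns with probability at least a convergent product, hence at least $c$. The cluster is then a bridge. So the sum over bridges diverges and $G(s)\ge1$. Thus $G(1)=1$. ∎

Write $E_h$ for expectation under $\nu_h$. Differentiating in $h$ gives
$$E_h[y+\varphi'(h)\ell]=0,\qquad E_h[(y+\varphi'(h)\ell)^2]=|\varphi''(h)|\,E_h\ell,\tag{5}$$
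$$\sum_\xi|\nu_h(\xi)-\nu_{h'}(\xi)|\,e^{c_0|\xi|/2}\le C|h-h'|.\tag{6}$$

## 5. Almost all rings can be cut

Fix $\eta>0$ small in terms of $p$, and then $\varepsilon>0$ small in terms of $\eta$. Consider a ring of area $a$, and let $m$ be the centre of the bounding box of $\gamma$.

* The ring is *round* if $\gamma$ surrounds $m$ and $D$ lies in the tube of radius $\varepsilon R$ around $m+R\partial K$.
* A vertex $v$ of $D$ has *type* $i\in\{0,1\}$ if all vertices of $D$ in $B(v,\kappa R/4)$ lie in $v+\mathcal Y_i$.
* The *windows* are the pair $(\zeta_1^*,1)$ and the pairs $(\zeta,0)$, with $\zeta$ in a fixed finite $\eta$-dense subset of the bottom quarter of $\partial K$.

A ring is *good* if it is round, $|D|\le MR$, and the following holds for it and its three rotations: for each window $(\zeta,i)$, the ball $B(m+R\zeta,\eta R)$ contains at least $c_1R$ vertices of type $i$.

**Proposition 8.** For suitable $M,c_1,c>0$ and large $a$, the rings of area $a$ that are not good have total weight at most $e^{-(2|K|+c)R}$.

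*Proof.* By symmetry and a union bound, it suffices to treat one window $(\zeta,i)$. Root the ring at $0$. Choose $M$ so that $|D|>MR$ has probability at most $e^{-3|K|R}$.

The convex hull of a lattice circuit of length $O(R)$ has $O(R^{2/3})$ vertices, and its boundary is an inscribed polygon. By Lemma 4 and (F3), for every fixed $M'$,
$$P(\text{a black circuit through $0$ of length}\le M'R\text{ encloses area}\ge a)\le e^{-2|K|R+o(R)}.\tag{7}$$

*Step 1: the shape of $\gamma$.* Take $\delta$ small in terms of $\varepsilon$, and write $o_\delta$ for quantities that tend to $0$ with $\delta$. By Lemma 4, at a cost $e^{-(2|K|+\delta)R}$, we may assume that every polygon inscribed in $\gamma$ with at most $\rho R$ vertices has $\tau$-length at most $(2|K|+2\delta)R$.

By (F3), the hull $H$ of $\gamma$ has $\tau$-perimeter at least $2|K|R$ and is within $o_\delta R$ of $m+RK$. By (F2), its sides have length at most $o_\delta R$, and their directions are within $o_\delta$ of the corresponding tangents.

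Insert any vertex of $\gamma$ into the polygon $\partial H$. By (1), this adds at least $cd^2/R$ to the $\tau$-length, where $d$ is the distance from the vertex to the side being replaced. So each arc of $\gamma$ between consecutive hull vertices stays within $o_\delta R$ of its side. In particular, $\gamma$ surrounds $m$.

*Step 2: detours.* Let $\mu$ be the anticlockwise unit tangent at $\zeta$, and let $t\in\partial K$ have normal $\mu$. Choose hull vertices $x,x'$ before and after $m+R\zeta$, at distance $(\eta/2+o_\delta)R$ from it. Let $\pi$ be the arc of $\gamma$ between them.

The hull sides from $x$ to $x'$ have total $\tau$-length at most $t\cdot(x'-x)+C\eta|x'-x|$. For large $L$, replacing these sides by the $L$-skeleton of $\pi$ gives an inscribed polygon with at most $\rho R$ vertices. The replacement therefore adds at most $2\delta R$. Since $\eta$ and $\delta/\eta$ are small, Lemma 5 applies to $\pi$.

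Let $v$ be a distinguished vertex. The rest of $\gamma$ lies within $o_\delta R$ of a part of $m+R\partial K$ that is at distance at least $c\eta R$ from the downward ray from $v$. Within $B(v,\kappa R/2)$, it lies in $v+\mathcal Y_i$. This is because the lower half of $\partial K$ is a graph, strictly increasing on its right half. It also follows that the detours lie outside $\gamma$.

The event that $\gamma$ is the outer boundary of an open cluster depends only on the edges on or inside $\gamma$. Given this event, at least $cR$ detours are black, except with probability $e^{-cR}$. Substituting them gives a black circuit through $0$ of length $O(R)$ and area at least $a$.

*Step 3: decorations.* Apply Lemma 6, with $\varepsilon'\ll\varepsilon$, to the family of all circuits obtainable in this way. If its conclusion holds, then $D$ lies within $\varepsilon'R$ of $\Gamma$ and has at least $cR$ vertices of type $i$ among the distinguished vertices of $\Gamma$. Since $\gamma\subset D$, the centres of $\gamma$ and $\Gamma$ differ by at most $C(\varepsilon'+o_\delta)R$. So $D$ is round, and these vertices lie in the required ball.

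By (7), the exceptional events in Steps 2 and 3 have probability at most $e^{-2|K|R-cR+o(R)}$. ∎

## 6. Cutting and tilting

### The four bridges

A *$j$-corner* of a round ring is a vertex $v$ such that all vertices of $D$ in $B(v,\kappa R/4)$ lie in $v+J^{j-1}\mathcal Y_1$. Fix a continuous $\chi:\mathbb R^2\to[0,1]$ equal to $1$ on $B(0,\eta)$ and to $0$ outside $B(0,2\eta)$. Put
$$\chi_j(v)=\chi\big((v-m)/R-\zeta_j^*\big),\qquad T_j=\sum_{j\text{-corners }v}\chi_j(v).$$

Choose $j$-corners $z_j$ with $\chi_j(z_j)>0$. A diagonal segment through $z_j$ crosses the tube and meets $D$ only at $z_j$. These four segments cut $D$ into connected graphs $z_j+J^jD_j$ running from $z_j$ to $z_{j+1}$.

Each $D_j$ is a bridge, ending at a point $(N_j,Y_j)$. It is *roofed*, meaning that its vertices other than the two endpoints satisfy
$$x_2<x_1\quad\text{and}\quad x_2-Y_j<N_j-x_1 .$$
These assertions follow from the corner condition near the ends, and from roundness elsewhere.

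The roof conditions separate consecutive bridges, so the only edges touching two bridges are the four at each corner. The circuit $\gamma$ is the concatenation of the four highest paths. Writing $\operatorname{ar}(z)$ for the area of the quadrilateral $z_0z_1z_2z_3$, we get
$$w(D)=\prod_j\bar w(D_j),\qquad a=\operatorname{ar}(z)+\sum_j\big(A(D_j)-\tfrac12N_jY_j\big).\tag{8}$$

Call a bridge *fine* if all its pieces have width at most $10\eta R$. A *marked ring* is a round ring with corners as above for which all four bridges are fine. In a good ring, the vertices of type $0$ ensure that every choice of corners is allowed, and $T_j\ge c_1R$.

Define
$$Z_f(z)=\sum_{\substack{\text{marked rings of area }a\\ \text{with corners }z}}w(D)\,f(b(D)/R)\prod_j\frac{\chi_j(z_j)}{\max(T_j,c_1R)} .$$
Summed over the markings of a ring, the product equals $1$ if the ring is good, and is at most $1$ otherwise. By Proposition 8,
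$$\sum_{a(D)=a}w(D)f(b(D)/R)=\sum_zZ_f(z)+O(e^{-(2|K|+c)R}).\tag{9}$$
Here $z$ runs over $(\mathbb Z^2)^4/\mathbb Z^2\cong\mathbb Z^6$. Only those $z$ for which $\zeta=z/R$ is within $C\eta$ of $\zeta^*$ contribute.

### The tilt

For $\zeta\in(\mathbb R^2)^4/\mathbb R^2$ near $\zeta^*$, put
$$(l_j,y_j)=J^{-j}(\zeta_{j+1}-\zeta_j),\qquad \alpha=|K|-\operatorname{ar}(\zeta)+\tfrac12\sum_jl_jy_j.$$
For bridges of widths $N_j=Rl_j$, the endpoint and area constraints read $\mathbf V=\mathbf v$, where
$$\mathbf V=\Big(Y_0,\dots,Y_3,\sum_jA(D_j)\Big),\qquad \mathbf v=(Ry_0,\dots,Ry_3,R^2\alpha).$$
We have $\mathbf v\in\mathbb Z^5$, because $\operatorname{ar}(z)-\frac12\sum N_jY_j$ is the signed area of an axis-parallel lattice polygon.

Consider
$$\Psi(\zeta;h,\lambda)=\sum_j\Big(\int_0^{l_j}\varphi(h_j+\lambda s)\,ds+h_jy_j\Big)+\lambda\alpha .$$
Its Hessian in $(h_0,\dots,h_3,\lambda)$ is negative definite. Its critical point equations are
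$$y_j=-\int_0^{l_j}\varphi'(h_j+\lambda s)\,ds,\qquad \alpha=-\sum_j\int_0^{l_j}s\,\varphi'(h_j+\lambda s)\,ds.\tag{10}$$
At $\zeta^*$ they are solved by $h_j=-\kappa$, $\lambda=1$. The implicit function theorem gives a smooth solution nearby. Let $I(\zeta)$ be the critical value.

Since $\eta$ is small, we have $0<\lambda\le2$ and $|h_j+\lambda s|<h_*$ on $[0,l_j]$. Also, both the mean and the midpoint value of the slope $-\varphi'(h_j+\lambda s)$ lie in $[-\frac12,\frac12]$.

Let $\mathcal M$ be the set of $\zeta$ near $\zeta^*$ whose four points lie on a translate of $\partial K$. This translate is unique by strict convexity, and the tangents at $\zeta_0^*$ and $\zeta_1^*$ are not parallel. So $\mathcal M$ is a smooth submanifold of dimension $4$ in $\mathbb R^6$.

By (10), the four arcs with slopes $-\varphi'(h_j+\lambda s)$, rotated into place, form a Jordan curve through the $\zeta_j$ that encloses area $|K|$. Its $\tau$-length is $I(\zeta)$, since $\tau(1,-\varphi'(h))=\varphi(h)-h\varphi'(h)$. For $\zeta\in\mathcal M$, the curve is a translate of $\partial K$. By (F3),
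$$I=2|K|\ \text{on }\mathcal M,\qquad I(\zeta)\ge2|K|+c\,d(\zeta,\mathcal M)^2.\tag{11}$$

### The tilted chain

Consider one bridge and drop the index $j$. Write $h(s)=h_j+\lambda s$, extended as a constant beyond $s=l$. Under $\mathbf P$, start from $k_0=0$, draw $\xi_i$ with law $\nu_{h(k_i/R)}$, and set $k_{i+1}=k_i+\ell(\xi_i)$.

A bridge $\xi_0\cdots\xi_{n-1}$ of width $N$ has $A=\sum_i(k_iy(\xi_i)+A(\xi_i))$. Consequently
$$\bar w\,\exp\Big(R\int_0^l\varphi(h(s))\,ds+h(0)Y+\frac{\lambda A}R\Big)=e^U\,\mathbf P(\xi_0,\dots,\xi_{n-1}),\tag{12}$$
where $U=\sum_{k_i<N}U_i$ and
$$U_i=\int_{k_i}^{k_{i+1}}\big[\varphi(h(s/R))-\varphi(h(k_i/R))\big]ds+\frac{\lambda A(\xi_i)}R .$$

We have $|U_i|\le4\ell(\xi_i)|\xi_i|/R$. For $\eta\le c_0/160$, Proposition 7 shows that the conditional mean of $e^{2U_i}1\{\ell(\xi_i)\le10\eta R\}$ is at most $1+C/R$. Hence $\mathbf E[e^{2U};\text{fine}]\le C$.

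Let $\mathbf Q$ be the measure (12) on fine bridges of width $N$. We use the same letters $\mathbf P,\mathbf Q$ for the products over the four bridges. By Cauchy–Schwarz, $\mathbf Q(E)\le C\,\mathbf P(E)^{1/2}$. By (8) and (12),
$$Z_f(z)=R^{-4}e^{-RI(\zeta)}\,\mathbf Q[\Phi;\mathbf V=\mathbf v],\qquad \Phi=f(b/R)\prod_j\frac{\chi_j(z_j)}{\max(T_j/R,c_1)},\tag{13}$$
where $\Phi$ is set to $0$ unless the bridges come from a marked ring. Note that $\Phi$ is bounded.

## 7. The local limit theorem

Call an event *one-sided* if it concerns one bridge and is determined either by the pairs $(k_i,\xi_i)$ with $k_i\le2N/3$, or by those with $k_i\ge N/3$.

**Lemma 9.** Uniformly in $z$ and in one-sided events $E$,
$$\mathbf Q(E,\mathbf V=\mathbf v)\le CR^{-7/2}\,\mathbf P(E)^{1/2}+Ce^{-cR}.$$

*Proof.* Call the two paths $(0,0)\to(1,0)\to(1,y)\to(2,y)$, $y=1,2$, *special* pieces. In each bridge choose an interval of about $N/3$ columns that is not used by $E$. Let the $\sigma$-field $\mathcal F$ record all the pieces, except that it does not distinguish between the two special pieces when they start in these intervals.

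Under $\mathbf Q$, given $\mathcal F$, the hidden choices are independent, with probabilities bounded away from $0$ and $1$. Switching the choice at column $k$ changes $(Y,A)$ by $(1,k+1)$.

Let $\mathcal G\in\mathcal F$ be the event that each interval contains at least $c_2R$ disjoint strings of the form "special, special, single edge, special". For small $c_2$, Proposition 7 gives $\mathbf P(\mathcal G^c)\le Ce^{-cR}$.

Let $u,u'\in[-\pi,\pi]$. Put $\vartheta_k=u+(k+1)u'$ and $d=\min(1,|u|+R|u'|)$, and let $\|\cdot\|$ be the distance to $2\pi\mathbb Z$. We claim that on $\mathcal G$, the sum of $\|\vartheta_k\|^2$ over the hidden choices of one bridge is at least $cRd^2$. Fix a small $s_0>0$. There are three cases.

* If $|u'|\ge s_0$, use $u'=\vartheta_{k+5}-2\vartheta_{k+2}+\vartheta_k$ on each string.
* If $|u|\ge2N|u'|$, then every $\|\vartheta_k\|\ge|u|/2\ge cd$.
* Otherwise $d\le CR|u'|$. The number of $k<N$ with $\|\vartheta_k\|\le s_0d$ is then at most $(N|u'|+2)(2s_0d/|u'|+1)\le Cs_0R+2$. This is less than $c_2R$ for small $s_0$.

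This proves the claim. So on $\mathcal G$, for $\mathbf u=(u_0,\dots,u_3,u')\in[-\pi,\pi]^5$,
$$\big|\mathbf Q[e^{i\mathbf u\cdot\mathbf V}\mid\mathcal F]\big|\le\exp\Big(-cR\min\big(1,\textstyle\sum_ju_j^2+R^2u'^2\big)\Big).\tag{14}$$
The integral of the right side is $O(R^{-7/2})$. Fourier inversion proves the lemma. ∎

For the rest of this section, $R\to\infty$ and $z/R$ converges to a point $\zeta\in\mathcal M$, represented on $\partial K$. All limits below depend only on $\zeta$.

Call $E$ *negligible* if $\mathbf Q(E,\mathbf V=\mathbf v)=o(R^{-7/2})$. A quantity *converges conditionally* if each fixed deviation from its limit is negligible. We need two estimates on the chain.

**Law of large numbers.** Let $g(s;\xi_0,\dots,\xi_r)$ be continuous in $s$ and bounded by a polynomial in the sizes of the pieces. Let $\bar g(s)$ be its mean for independent pieces of law $\nu_{h(s)}$, divided by $E_{h(s)}\ell$. Then
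$$\sup_{s'\le l}\Big|\frac1R\sum_{k_i<s'R}g(k_i/R;\xi_i,\dots,\xi_{i+r})-\int_0^{s'}\bar g(s)\,ds\Big|\longrightarrow0,\tag{15}$$
both in $\mathbf P$-probability and conditionally. Terms involving pieces beyond column $N$ are omitted.

Indeed, by (6), the $i$th term minus $\bar g(k_i/R)\ell(\xi_i)$ has conditional mean $O(1/R)$ and bounded second moment. Split the indices modulo $r+1$ and apply Doob's inequality. What remains is a Riemann sum. This proves (15) under $\mathbf P$.

For the conditional statement, Lemma 9 first shows that it is negligible for some piece to have more than $\log^2R$ vertices. Then split the sum at column $N/2$ and apply Lemma 9 to each half.

Taking $g=y$ shows that, outside a negligible event, the bridges lie within $o(R)$ of the four arcs of $R\partial K$. If they are also roofed and $\mathbf V=\mathbf v$, they form a round ring of area $a$ with corners $z_j$.

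**Drift estimate.** Suppose a fixed linear form $\mathbf n\cdot X$ has mean at least $c$ under all the laws used in some range of columns. Consider the event that a piece starts at a given column $k$ of the range, and that $\mathbf n\cdot x'\le\mathbf n\cdot x$ for a vertex $x$ of that piece and a vertex $x'$ of a piece starting in the range at least $d$ columns later. This event has $\mathbf P$-probability at most $Ce^{-cd}$.

To see this, note that for small $s,s'>0$ the process $\exp(-s\sum_i(\mathbf n\cdot X(\xi_i)-s'\ell(\xi_i)))$ is a supermartingale. Combine this with the exponential tails of the sizes of the two pieces.

**Proposition 10.** $R^{7/2}\,\mathbf Q(\text{all bridges roofed},\ \mathbf V=\mathbf v)\to\psi(\zeta)\in(0,\infty)$.

*Proof.* Let $\mathcal R_r$ be the event that, in each bridge, the pieces with $k_i<r$ satisfy the first roof inequality and the pieces with $k_{i+1}>N-r$ satisfy the second.

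Apply the drift estimate with $\mathbf n=(1,-1)$ on the first half of a bridge, and with $\mathbf n=(1,1)$ on the second half. It shows that the remaining violations of the first inequality in the first half, or of the second in the second half, form one-sided events of probability at most $Ce^{-cr}$. Violations in the opposite halves are negligible, because the limiting arc lies below its chord. By Lemma 9, replacing "roofed" by $\mathcal R_r$ changes the normalized quantity by at most $Ce^{-cr}+o(1)$.

We compute the limit for $\mathcal R_r$ by Fourier inversion, with $u_j$ scaled by $R^{-1/2}$ and $u'$ by $R^{-3/2}$. Estimate (14), with the middle thirds as intervals, provides domination. It remains to find the pointwise limit.

Put $\bar y_i=y(\xi_i)+\varphi'(h(k_i/R))\ell(\xi_i)$. By (5), these are martingale differences. By (10), the coordinates of $\mathbf V-\mathbf v$ are the four sums $\sum\bar y_i$, up to errors $O_{\mathbf P}(1)$, and the total of the four sums $\sum k_i\bar y_i$, up to an error $O_{\mathbf P}(R)$. By (5), (15) and the martingale central limit theorem, the rescaled vector converges to a centred Gaussian. Its covariance $\Sigma$ is the nondegenerate form
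$$\sum_j\int_0^{l_j}(u_j+u's)^2\,|\varphi''(h_j+\lambda s)|\,ds .$$

Next,
$$U_i=\frac\lambda R\Big(\tfrac12\varphi'(h(k_i/R))\ell(\xi_i)^2+A(\xi_i)\Big)+O\big(\ell(\xi_i)^3/R^2\big),$$
except possibly for the last piece, whose contribution tends to $0$. By (15) and the second moment bound, $e^U1_{\rm fine}$ converges in $L^1(\mathbf P)$ to a constant $\varpi_j>0$ for the $j$th bridge.

The pieces starting within $R^{1/4}$ columns of either end may be omitted from the martingales. The Gaussian limit is then unchanged by conditioning on the initial pieces. These pieces satisfy their constraint with limiting probability $e_{j,r}^-$, computed for independent pieces of law $\nu_{h_j}$.

Condition on the chain up to its first renewal after $N-R^{1/4}$. By (6), the pieces from there to column $N$ are within $O(R^{-1/2})$, in total variation, of independent pieces of law $\nu_{h(l)}$. The renewal theorem applies uniformly, since the tails are uniformly exponential and $\nu_h(\ell=1)\ge c$. So the conditional probability of renewing at $N$ and satisfying the final constraint converges in probability to $e_{j,r}^+/E_{h(l)}\ell$. Here $e_{j,r}^+$ is the probability of the constraint for independent pieces laid backwards from the endpoint.

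As $r\to\infty$, the numbers $e_{j,r}^\pm$ decrease to escape probabilities $e_j^\pm$. These are positive, because the drift points away from the roof and the sequence may begin with any number of single edges. Thus
$$\psi(\zeta)=\frac1{(2\pi)^{5/2}\sqrt{\det\Sigma}}\prod_j\frac{\varpi_j\,e_j^-e_j^+}{E_{h_j+\lambda l_j}\ell}.\qquad∎$$

**Lemma 11.** On the event that all bridges are roofed, $b(D)/R$ and $T_j/R$ converge conditionally to finite constants $\beta(\zeta)$ and $t_j(\zeta)$.

*Proof.* By (15), outside a negligible event, $|D|\le CR$, and the pieces within $sR$ columns of the end of a bridge have total size at most $CsR$. In the local sums below we may therefore discard these pieces and then let $s\to0$. The other pieces are at distance of order $R$ from the other bridges.

*The quantity $b$.* In (3), $a-|F|$ is a sum over pieces. Each piece contributes the number of cells in its bounded faces above its highest path, which is at most $|\xi|^2$. So (15) applies.

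Define $\beta_x^r$ like $\beta_x$, using only circuits of diameter at most $r$. Then $|\beta_x-\beta_x^r|\le Ce^{-c\max(r,d(x,D))}$, so the total error is at most $Ce^{-cr}|D|$. For $x\in F$, the number $\beta_x^r$ depends only on $D\cap B(x,r+1)$, and vanishes if that set is empty.

Near a bridge, the cells of $F$ in the columns of $\xi_i$ are those in the upper unbounded component of the strip of $\xi_i$ with $\xi_i$ removed. Their total contribution to $\sum\beta_x^r$ is thus a polynomially bounded function of $\xi_{i-r-2},\dots,\xi_{i+r+2}$. Apply (15) and let $r\to\infty$.

*The quantities $T_j$.* We treat the contribution of the bottom bridge to $T_1$; the other cases are the same. By closeness to $R\partial K$, the weight $\chi_1(v)$ is, up to $o(1)$, a continuous function of the rescaled column of $v$. For the same reason, the corner condition can fail only within distance $o(R)$ of $v$. In this range of columns the vertical drift is bounded below by a positive constant.

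Call $v\in\xi_i$ an *$r$-local corner* if $\xi_{i-r},\dots,\xi_{i+r}$ lie in $v+\mathcal Y_1$. The weighted number of these vertices obeys (15). If such a $v$ is not a corner, then $\xi_i$ belongs to a pair of pieces in this range, more than $r$ apart, of which the later is not strictly above the earlier.

By the drift estimate with $\mathbf n=(0,1)$ and Cauchy–Schwarz, the total size of the pieces in such pairs has mean at most $Ce^{-cr}R$. Events concerning this total are one-sided. Apply Markov's inequality and Lemma 9, and let $r\to\infty$. ∎

### Proof of Theorem 3

By (13) and Lemma 9,
$$|Z_f(z)|\le CR^{-15/2}e^{-RI(z/R)}.$$
If $z/R\to\zeta\in\mathcal M$, then Proposition 10 and Lemma 11 give
$$R^{15/2}e^{RI(z/R)}Z_f(z)\to W(\zeta)f(\beta(\zeta)),\qquad W(\zeta)=\psi(\zeta)\prod_j\frac{\chi(\zeta_j-\zeta_j^*)}{\max(t_j(\zeta),c_1)} .$$

Write $\sum_zZ_f(z)=R^6\int Z_f(\lfloor R\zeta'\rfloor)\,d\zeta'$. Use tubular coordinates $\zeta'=\zeta+x/\sqrt R$, with $\zeta\in\mathcal M$ and $x$ in the two-dimensional normal space. The rescaling contributes a factor $R^{-1}$.

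By (11), the Hessian $H_\zeta$ of $I$ on the normal space is uniformly positive definite, and
$$R\big(I(\lfloor R\zeta'\rfloor/R)-2|K|\big)\to\tfrac12\,x\cdot H_\zeta x .$$
Also by (11), the normalized integrand is at most $Ce^{-c|x|^2}$. Since $6-1-\frac{15}2=-\frac52$, dominated convergence gives
$$R^{5/2}e^{2|K|R}\sum_zZ_f(z)\to\int_{\mathcal M}f(\beta(\zeta))\,\frac{2\pi\,W(\zeta)}{\sqrt{\det H_\zeta}}\,d\zeta=:\int f\,d\mathfrak m .$$
The function $W$ is bounded, and it is positive near $\zeta^*$. Together with (9), this proves Theorem 3, and hence Theorem 2. ∎

By (4) and Proposition 8, the support of $\mathfrak m$ is bounded above.

## 8. The interior of the cluster

**Lemma 12.**

1. For every ring of area $a$ and every $u\ge0$, we have $E_De^{u(S-E_DS)}\le e^{Cau^2}$.
2. For good rings and each fixed $s\ge0$, we have $P_D(S=n)\le C_sR^{-1}e^{-s(n-E_DS)/R}$.
3. There is a centred Gaussian density $\mathfrak g$, with variance $\sigma^2>0$ depending only on $p$, with the following property. Along any sequence of good rings with $R\to\infty$ and $b(D)/R$ bounded,
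$$\sup_n\big|R\,P_D(S=n)-\mathfrak g((n-E_DS)/R)\big|\to0 .$$

*Proof.* Write $|F|-S=\sum_kS_k$. Here $S_k$ counts the cells of $F$ for which the least sup-norm diameter of a surrounding black circuit in $F$ is $k$. The corresponding indicators have mean at most $Ce^{-ck}$. They split into $Ck^2$ classes, each consisting of independent variables. The sum $Z$ over one class satisfies
$$\operatorname{Var}Z\le Cae^{-ck},\qquad Ee^{-u(Z-EZ)}\le\exp(Cae^{-ck}u^2)\quad(u\ge0).$$
Hölder's inequality, with weights proportional to $e^{-ck/2}$, gives part 1. Minkowski's inequality shows that $\sum_{k>r}S_k$ has standard deviation at most $CRe^{-c'r}$.

In the setting of part 3, (4) gives $|F|\sim|K|R^2$, and only $O_r(R)$ cells lie within $2r$ of $D$. Apart from those cells, $\sum_{k\le r}S_k$ is the sum over $F$ of a fixed bounded, stationary, finitely dependent field. After centring and division by $R$, it therefore converges to a normal law with some variance $\sigma_r^2\ge0$. Letting $r\to\infty$ shows that $(S-E_DS)/R$ converges to a normal law with variance $\sigma^2=\lim\sigma_r^2$.

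We now extract a Bernoulli part. For a good ring, $F$ contains $B(m,cR)$. Indeed, $\gamma$ passes through each vertex of type $0$ in a window, and the column above that vertex leads out of the tube without meeting $D$.

Place $cR^2$ disjoint $3\times3$ blocks of cells in this ball. Call a block *active* if the eight bonds joining its outer cells in a cycle are open and these cells belong to the cluster counted by $S$. Let $G$ be the number of active blocks. Harris gives $EG\ge cR^2$, and the decomposition above gives $\operatorname{Var}G\le CR^2$. So $P_D(G<c_3R^2)\le CR^{-2}$ for some $c_3>0$.

Condition on all bonds except the four at the centre of each block whose outer cycle is open. This determines $G$, and $S$ is then a constant plus a $\operatorname{Bin}(G,1-q^4)$ variable. Hence
$$|E_D[e^{iuS};G\ge c_3R^2]|\le e^{-cR^2u^2}\qquad(|u|\le\pi).$$
This shows that $\sigma>0$, and Fourier inversion gives part 3.

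After tilting by $e^{sS/R}$, the conditional law is still a shifted binomial. On $\{G\ge c_3R^2\}$ its atoms are at most $C_s/R$. Use Cauchy–Schwarz on the complementary event, and apply part 1 to both terms. This gives $E_D[e^{s(S-E_DS)/R};S=n]\le C_s/R$, which is part 2. ∎

### Proof of Theorem 1

Put $a_0=n/\theta=|K|R_0^2$, so that $2|K|R_0=\omega\sqrt n$. For small $\varepsilon_1>0$, the following rings contribute $O(e^{-(2|K|+c)R_0})$ to the sum in (2).

* Rings with $a>2a_0$, by Theorem 3.
* Rings with $a\ge(1-\varepsilon_1)a_0$ that are not good, by Proposition 8.
* Rings with $a<(1-\varepsilon_1)a_0$. Those with $|D|>MR_0$ have total weight at most $e^{-3|K|R_0}$. For the others, (4) gives $n-E_DS\ge\varepsilon_1n-CR_0$, so $P_D(S=n)\le e^{-cR_0^2}$ by Lemma 12(1).

For the remaining rings write $a=a_0+xR_0$. Then
$$2|K|(R-R_0)=\frac{2R_0}{R+R_0}\,x,\qquad n-E_DS=-\theta xR_0-b(D).$$
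Define
$$\Theta_n(x)=R_0^{7/2}e^{2|K|R_0}\sum_{D\text{ good},\ a(D)=a}w(D)\,P_D(S=n).$$

Apply Theorem 3 and Lemma 12(2), with $s=0$ for $x\ge0$ and $s=3/\theta$ for $x<0$. Since $b(D)\le CR$ for good rings, this gives $\Theta_n(x)\le Ce^{-|x|/2}$.

If $x_n\to x$, then Theorem 3 and Lemma 12(3) give
$$\Theta_n(x_n)\to e^{-x}\int\mathfrak g(\theta x+\beta)\,\mathfrak m(d\beta).$$
Here rings with large $|b(D)|/R$ are discarded using the tightness in Theorem 3 and the bound $P_D(S=n)\le C/R$.

The values of $x$ are spaced by $1/R_0$. By (2) and dominated convergence,
$$P(|\mathcal C|=n)\sim n\,R_0^{-5/2}e^{-2|K|R_0}\iint e^{-x}\mathfrak g(\theta x+\beta)\,dx\,\mathfrak m(d\beta).$$
Evaluating the Gaussian integral, this equals $\Lambda_pn^{-1/4}e^{-\omega\sqrt n}$ with
$$\Lambda_p=\theta^{1/4}|K|^{5/4}\,e^{\sigma^2/(2\theta^2)}\int e^{\beta/\theta}\,\mathfrak m(d\beta).\tag{16}$$
The measure $\mathfrak m$ is finite and nonzero, and its support is bounded above. So $0<\Lambda_p<\infty$. ∎
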